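\documentclass[11pt, oneside]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\newcommand\Ex{{\mathbb E}}
\newcommand\Prob{{\mathbb P}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cK{{\mathcal K}}
\newcommand\cN{{\mathcal N}}
\newcommand\cS{{\mathcal S}}
\newcommand\fD{{\mathfrak D}}
\newcommand\fL{{\mathfrak L}}
\newcommand\fm{{\mathfrak m}}
\newcommand\one{{\bf 1}}
\newcommand\eps{\varepsilon}
\newcommand\bra[1]{\langle #1 \rangle}
\DeclareMathOperator{\DP}{DP}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The Green--Kubo formula for the Toda lattice\\ and Dirichlet processes}
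\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
In thermal equilibrium, the Lax matrix of the Toda lattice is the random Jacobi matrix which arises from Gaussian beta ensembles at high temperature. Generalized hydrodynamics predicts that ballistic transport in this lattice has a diffusive correction with explicit coefficients. We prove the formula for these coefficients at every temperature and pressure. For the momentum, the energy and all higher conserved charges, the Green--Kubo integral with the Drude weight subtracted converges in the Ces\`aro sense. Its limit is finite and positive, and is given by the formula of De Nardis, Bernard and Doyon in lattice coordinates. The proof starts from a theorem of Nakano, Trinh and Trinh, by which the spectral measure of the half-line Lax matrix is a Dirichlet process. From it we derive an expansion of the logarithm of the tau function up to the second Poisson chaos, and we show that the second chaos carries all of the diffusion.
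\end{abstract}

\section{Introduction}

The Toda lattice is the chain of particles with positions $q_n$, momenta $p_n$ and Hamiltonian $\sum_n (p_n^2/2 + e^{q_n - q_{n+1}})$. Spohn \cite{Spohn-GGE} observed that its Gibbs states are governed by beta ensembles at high temperature (see also \cite{GM}). This link is the basis of the generalized hydrodynamics of the lattice \cite{Doyon-Toda, Spohn-book}. The ballistic part of that theory has recently become rigorous. Aggarwal \cite{A1, A2} established the scattering relation and the effective velocities of quasiparticles. Aggarwal and Nicoletti obtained Gaussian fluctuations of the integrated currents \cite{AN1} and the hydrodynamic limit on the Euler scale \cite{AN2}.

This paper treats the next order, where diffusion appears. The second moment of an equilibrium space-time correlation is expected to grow like $\fD t^2 + \fL t$. Here $\fD$ is the Drude weight and $\fL$ is the Green--Kubo, or Onsager, coefficient. De Nardis, Bernard and Doyon \cite{DBD} predicted an exact formula for $\fL$ in integrable systems (see also \cite{GHKV, Spohn-book}). For hard rods, the formula is a classical result \cite{LPS, Spohn-1982}. For the Toda lattice, to our knowledge, even the finiteness of $\fL$ has been open. Limit theorems on the Euler scale do not detect $\fL$, because it is a correction of relative size $1/t$ to a covariance. We prove that $\fL$ exists and compute it.

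We first describe the model. Put $a_n = p_n$ and $b_n = e^{(q_n - q_{n+1})/2}$. The Lax matrix $L$ is the symmetric tridiagonal matrix on $\Z$ with $L(n,n) = a_n$ and $L(n,n+1) = b_n$. The equations of motion are
\begin{equation}\label{Toda}
	\dot a_n = b_{n-1}^2 - b_n^2, \qquad \dot b_n = \tfrac12 b_n (a_n - a_{n+1}).
\end{equation}
In thermal equilibrium all entries are independent, and
\[
	a_n \text{ is standard normal}, \qquad b_n^2 \sim \mathrm{Gamma}(c, 1).
\]
Any temperature and pressure reduce to this case by scaling $L$ and the time, with $c>0$ equal to the pressure divided by the temperature. The infinite system has a solution $L(t)$ which is stationary in time (Proposition~\ref{prop:flow}).

Each real polynomial $h$ gives a conservation law $\dot Q_n^h = j_{n-1}^h - j_n^h$, where
\[
	Q_n^h = h(L)(n,n), \qquad j_n^h = b_n\, h(L)(n,n+1).
\]
The choices $h(\lambda) = \lambda$ and $h(\lambda) = \lambda^2/2$ give the momentum and the energy. The total current correlation is a real positive definite function,
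\[
	C_h(t) = \sum_{n \in \Z} \Cov\big(j_n^h(t), j_0^h(0)\big) = \int_\R e^{i \omega t} \sigma_h(d\omega).
\]
Transport is determined by the behavior of the finite symmetric measure $\sigma_h$ near the origin.

To state the answer, let $\rho_c$ be the limiting measure of Gaussian beta ensembles in the regime $\beta N \to 2c$ \cite{ABG, DS}. Its density is
\[
	\rho_c(\lambda) = \frac{\Gamma(c)}{c} \frac{e^{-\lambda^2/2}}{\sqrt{2\pi}} \left| \int_0^\infty t^{c-1} e^{-t^2/2 + i \lambda t} dt \right|^{-2}.
\]
Put $\varrho = c \rho_c$, and write $\bra{\cdot, \cdot}$ and $\|\cdot\|$ for the inner product and the norm of $L^2(\varrho)$. Let
\[
	k_\lambda(x) = 2 \log|\lambda - x|, \qquad (\cK f)(\lambda) = \bra{k_\lambda, f}.
\]
For $f \in L^2(\varrho)$, there are unique functions $Gf$ and $\ell$ in $L^2(\varrho)$ such that
\begin{equation}\label{dressing}
\begin{aligned}
	(1 - \cK) Gf &= f + \text{const}, &\quad \bra{Gf, 1} &= 0,\\
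	(1 - \cK) \ell &= \text{const}, & \bra{\ell, 1} &= 1.
\end{aligned}
\end{equation}
The function $\ell$ is strictly positive (Lemma~\ref{lem:dressing}). Define
\[
	\mu = \ell \varrho, \qquad v_h = \frac{Gh}{\ell}, \qquad \Theta(\lambda, \lambda') = (G k_{\lambda'})(\lambda) - \ell(\lambda),
\]
and write $v$ for $v_h$ when $h(\lambda) = \lambda$. In physical terms, $\mu$ is the density of states, $v$ is the effective velocity measured in lattice sites, and $\Theta$ is the dressed scattering shift. Here is the main result.

\begin{theorem}\label{thm:main}
Let $c > 0$ and let $h$ be a real polynomial. Put
\begin{align*}
	\fD(h) &= \int v^2 (Gh)^2 d\mu,\\
	\fL(h) &= \frac12 \iint |v(\lambda) - v(\lambda')|\, \Theta(\lambda, \lambda')^2 \big(v_h(\lambda) - v_h(\lambda')\big)^2 \mu(d\lambda) \mu(d\lambda').
\end{align*}
Both are finite, and $\fL(h) > 0$ unless $h$ is constant. We have
\begin{equation}\label{low-frequency}
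	\sigma_h(\{0\}) = \fD(h), \qquad \lim_{\eps \downarrow 0} \frac{\sigma_h((0, \eps])}{\eps} = \frac{\fL(h)}{2\pi}.
\end{equation}
Consequently, the Green--Kubo formula
\begin{equation}\label{GK}
	\lim_{T \to \infty} \int_{-T}^T \Big(1 - \frac{|t|}{T}\Big) \big(C_h(t) - \fD(h)\big) dt = \fL(h)
\end{equation}
holds, and as $t \to \infty$,
\begin{equation}\label{spreading}
	\sum_{n \in \Z} n^2 \Cov\big(Q_n^h(t), Q_0^h(0)\big) = \fD(h)\, t^2 + \fL(h)\, t + o(t).
\end{equation}
\end{theorem}

Polarization in $h$ gives the whole Onsager matrix. Its entries include the regular parts of the viscosity and of the thermal conductivity. The expression for $\fD$ is the known one from \cite{Doyon-Toda, Spohn-book}, and belongs to the ballistic order studied in \cite{AN1}. The expression for $\fL$ is that of \cite{DBD}, with the dressing adapted to lattice coordinates (Remark~\ref{rem:DBD}).

Our starting point is a theorem of Nakano, Trinh and Trinh \cite[Theorem 1.2]{NTT}. Let $H$ be the restriction of $L$ to the sites $n \ge 1$. They proved that the spectral measure $\nu_c$ of $H$ at the first site is the Dirichlet process $\DP(\rho_c, c)$. Now $b_0^2$ is a $\mathrm{Gamma}(c,1)$ variable independent of $H$, so $b_0^2 \nu_c$ is a gamma process \cite{Ferguson}. This means that
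\[
	\gamma := b_0^2 \nu_c = \sum_i e^{-u_i} \delta_{\lambda_i},
\]
where the points $z_i = (\lambda_i, u_i)$ form a Poisson process $\cN$ on $\R^2$ with intensity
\[
	\fm(d\lambda\, du) = \varrho(d\lambda)\, e^{-e^{-u}} du.
\]
The Toda dynamics on the half-line is the free motion $u_i \mapsto u_i + t \lambda_i$. All the nonlinearity lies in the way the lattice is recovered from $\cN$, which is through the tau functions
\[
	\tau_n(g) = \det \left( \int \lambda^{k+l} e^{-g(\lambda)} \gamma(d\lambda) \right)_{0 \le k, l < n}.
\]
Here $g$ is a real polynomial, and $g(\lambda) = t\lambda$ corresponds to the time $t$. Let $|g|$ be the sum of the absolute values of the coefficients of $g$. Let $I_1$ and $I_2$ be the single and double compensated Poisson integrals with respect to $\cN$.

\begin{theorem}\label{thm:tau}
Let $c, \eps > 0$, $d \ge 1$ and $0 < \kappa < 1/2$. For $n \ge 2$ and a polynomial $g$ with $\deg g \le d$ and $|g| \le n^{1-\kappa}$, put $\bar\phi = n \ell - Gg$ and
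\[
	f_1(z) = (\bar\phi(\lambda) - u)_+, \qquad f_2(z, z') = \Theta(\lambda, \lambda') \one_{\{u < \bar\phi(\lambda)\}} \one_{\{u' < \bar\phi(\lambda')\}}.
\]
Then, with $C$ depending only on $c, \eps, d$ and $\kappa$,
\[
	\Var\Big( \log \tau_n(g) - I_1(f_1) - \tfrac12 I_2(f_2) \Big) \le C n^{3/2 + \eps}.
\]
\end{theorem}

We now outline the argument. The currents are second derivatives of $\log \tau_n$. In Theorem~\ref{thm:tau}, the first chaos has size $n^{3/2}$ and produces $\fD$. The second chaos has size $n$ and produces $\fL$. The remainder is smaller by a power of $n$, which leaves room to move away from the boundary of the half-line. That diffusion in integrable systems should come from terms quadratic in the ballistic fluctuations is an idea of Medenjak, De Nardis and Yoshimura \cite{MDY} and Doyon \cite{Doyon-diffusion}, following a lower bound of Prosen \cite{Prosen}. Theorem~\ref{thm:tau} shows that nothing else contributes.

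To prove Theorem~\ref{thm:tau}, we add one point to $\cN$. The change of $\log \tau_n$ is described by a single random function $\phi$. A Thouless type formula and the Mecke formula give a closed equation for $\phi$. It plays the role of the scattering relation in \cite{A1, AN1}, and of the equilibrium condition in the continuum limit of the lattice \cite{DM}. We solve the equation to first order and then apply the Poincar\'e inequality. Section~\ref{sect:prelim} collects the tools. Theorem~\ref{thm:tau} is proved in Section~\ref{sect:tau} and Theorem~\ref{thm:main} in Section~\ref{sect:GK}. The infinite dynamics is constructed in Appendix~\ref{sect:flow}.

\section{Toda flows, Poisson processes and dressing}\label{sect:prelim}

\subsection{Toda flows and tau functions}

The flow of the Toda hierarchy associated with a polynomial $g$ is
\begin{equation}\label{hierarchy}
\begin{aligned}
	\dot a_n &= b_{n-1}\, g(L)(n-1,n) - b_n\, g(L)(n,n+1),\\
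	\dot b_n &= \tfrac12 b_n \big(g(L)(n,n) - g(L)(n+1,n+1)\big).
\end{aligned}
\end{equation}
The case $g(\lambda) = \lambda$ is \eqref{Toda}. We regard $H$ as the matrix obtained from $L$ by setting $a_n = b_n = 0$ for $n \le 0$. A \emph{local polynomial} $f = f_0$ is a polynomial in finitely many entries, and $f_n$ is its translate by $n$ sites. Constants may depend on a fixed bound $d \ge 1$ for the degrees of the polynomials that generate flows.

\begin{proposition}\label{prop:flow}
Almost surely, for every $g$, the system \eqref{hierarchy} started from $L$ or from $H$ has a unique solution whose entries are $O(\log(2 + |n|))$, locally uniformly in time. Denote its value at time $t$ by $\Phi_{tg} L$ or $\Phi_{tg} H$.
\begin{itemize}
\item[\rm(i)] The maps $\Phi_g$ commute with translations, $\Phi_g \Phi_{g'} = \Phi_{g + g'}$, and $\Phi_g L$ has the same law as $L$.
\item[\rm(ii)] The supremum of the absolute values of the entries of $\Phi_g H$, over sites $n \le N$ and $|g| \le N$, has $L^p(\Prob)$ norm $O(\log N)$ for every $p < \infty$.
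\item[\rm(iii)] Let $f, f'$ be local polynomials and $\kappa, A > 0$. As $n \to \infty$, uniformly for $|g|, |g'| \le n^{1-\kappa}$,
\[
	\big|\Cov\big(f_n(\Phi_g L), f'_0(\Phi_{g'} L)\big)\big| + \Ex\big[(f_n(\Phi_g L) - f_n(\Phi_g H))^2\big] = O(n^{-A}).
\]
\item[\rm(iv)] The measure $e^{-g} \nu_c$ is finite, and after normalization it is the spectral measure of $\Phi_g H$.
\end{itemize}
\end{proposition}

The proof is in the appendix. Let $\gamma_g = e^{-g} \gamma$ and $J = \Phi_g H$. By (iv), $\tau_n(g)$ is smooth in $g$, and $J$ is the Jacobi matrix of the orthonormal polynomials $\psi_0, \psi_1, \dots$ of $\gamma_g$. Let $\partial_h$ denote the derivative with respect to $g$ in the direction $h$. Differentiating the determinant in the basis $\psi_0, \dots, \psi_{n-1}$, we get
\begin{equation}\label{tau-derivatives}
\begin{aligned}
	\partial_h \log \tau_n &= - \sum_{k \le n} h(J)(k,k),\\
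	\partial_{h'} \partial_h \log \tau_n &= \sum_{k \le n < l} h'(J)(k,l)\, h(J)(l,k) =: j_n^{h', h}(J).
\end{aligned}
\end{equation}
Thus $j^{h',h}$ is a local polynomial, equal to $j^h$ when $h'(\lambda) = \lambda$. Since third derivatives commute, the derivatives along the flows satisfy
\begin{equation}\label{third}
	\partial_h\, j_n^{h',h} = \partial_{h'}\, j_n^{h,h}.
\end{equation}
Both sides are local polynomials and the entries of $H$ have densities. Hence \eqref{third} is an algebraic identity, and it holds on $\Z$ as well.

The Cauchy--Binet formula gives
\begin{equation}\label{Heine}
	\tau_n(g) = \sum_{|I| = n}\ \prod_{\{i, j\} \subset I} (\lambda_i - \lambda_j)^2 \prod_{i \in I} e^{-u_i - g(\lambda_i)}.
\end{equation}
Consider the orthogonal projection of $L^2(\gamma_g)$ onto the polynomials of degree less than $n$. Let $P = (P_{ij})$ be its matrix in the basis of normalized indicator functions of the atoms. Put
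\[
	\phi(\lambda) = \log \sum_{k < n} \psi_k(\lambda)^2 - g(\lambda).
\]
Adding or removing an atom changes the moment matrix by a matrix of rank one. Viewing $\tau_n(g)$ as a function of $\cN$, we therefore have, for $z = (\lambda, u)$ and a finite set $I$,
\begin{equation}\label{add-remove}
	\frac{\tau_n(\cN + \delta_z)}{\tau_n(\cN)} = 1 + e^{\phi(\lambda) - u}, \qquad
	\frac{\tau_n(\cN - \sum_{i \in I} \delta_{z_i})}{\tau_n(\cN)} = \det (1 - P)_{I \times I}.
\end{equation}
In particular, $P_{ii}$ is the probability that $i$ belongs to a random set drawn with the weights in \eqref{Heine}.

\subsection{Poisson calculus}

We use the following standard facts \cite{Last, LP}. Write $D_z F = F(\cN + \delta_z) - F(\cN)$. The Mecke formula states that for $U \ge 0$,
\[
	\Ex \sum_i U(z_i; \cN - \delta_{z_i}) = \Ex \int U(z; \cN)\, \fm(dz),
\]
and similarly for sums over pairs of distinct points. If $\Ex \int |U| d\fm < \infty$, define
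\[
	\mathcal I(U) = \sum_i U(z_i; \cN - \delta_{z_i}) - \int U d\fm.
\]
For deterministic $U$ this is $I_1(U)$. If $U$ is bounded and vanishes for $z$ outside a set of finite measure, then
\begin{equation}\label{isometry}
	\Ex[\mathcal I(U)^2] = \Ex \int U^2 d\fm + \Ex \iint D_{z'} U(z)\, D_z U(z')\, \fm(dz) \fm(dz').
\end{equation}
For square integrable kernels $f_1$ and $f_2$, with $f_2$ symmetric, $I_1(f_1)$ and $I_2(f_2)$ are centered and orthogonal. Their variances are $\int f_1^2 d\fm$ and $2 \int f_2^2 d\fm^{\otimes 2}$. Moreover, $D_z I_1(f_1) = f_1(z)$ and $D_z I_2(f_2) = 2 I_1(f_2(z, \cdot))$. Finally, every $F \in L^2(\Prob)$ which is a function of $\cN$ satisfies the Poincar\'e inequality
\begin{equation}\label{Poincare}
	\Var(F) \le \Ex \int (D_z F)^2 \fm(dz).
\end{equation}

\subsection{Dressing}

The density $\rho_c$ is continuous and is proportional to $\exp(-\lambda^2/2 + \cK 1(\lambda))$ \cite{NT}. So it is positive and at most $C (1 + |\lambda|)^{2c} e^{-\lambda^2/2}$. It follows that
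\begin{equation}\label{k-bound}
	\|k_\lambda\|_{L^p(\varrho)} \le C_p \log(2 + |\lambda|), \qquad p < \infty.
\end{equation}
Thus $\cK$ is a bounded symmetric operator, and $\cK f$ is continuous for every $f \in L^2(\varrho)$. Let $\Pi$ be the orthogonal projection onto $\{f : \bra{f, 1} = 0\}$.

\begin{lemma}\label{lem:dressing}
\begin{itemize}
\item[\rm(i)] The equations \eqref{dressing} have unique solutions, and $C^{-1} \Pi \le G \le \Pi$. If $(1 - \cK) y = f + \text{\rm const}$, then $y = Gf + \bra{y, 1} \ell$.
\item[\rm(ii)] We have $|Gf(\lambda) - f(\lambda)| \le C \|f\| \log(2 + |\lambda|)$ and $|\ell(\lambda)| \le C \log(2 + |\lambda|)$. The kernel $\Theta$ is symmetric, and
\[
	|\Theta(\lambda, \lambda') - k_\lambda(\lambda')| \le C \log(2 + |\lambda|) \log(2 + |\lambda'|).
\]
\item[\rm(iii)] We have $\ell_0 := \inf \ell > 0$, and $\Theta(\lambda, \lambda') < 0$ for all $\lambda \ne \lambda'$.
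\end{itemize}
\end{lemma}

\begin{proof}
(i) If $\bra{f, 1} = 0$, then $-\bra{f, \cK f} = 2 \int_0^\infty |\widehat{f\varrho}(s)|^2 ds / s \ge 0$. Hence
\[
	G = (1 - \Pi \cK \Pi)^{-1} \Pi, \qquad \ell = c^{-1} (1 + G \cK 1)
\]
are the unique solutions, and the other assertions follow.

(ii) The bounds follow from \eqref{dressing} and \eqref{k-bound}. The measure $\beta_x = \Theta(\cdot, x) \varrho + \delta_x$ has mass zero, and $\Theta(\lambda, x) = \int k_\lambda d\beta_x + \text{const}$. Integrating against $\beta_{x'}$, with $x' \ne x$, gives
\[
	\Theta(x', x) + \bra{\Theta(\cdot, x), \Theta(\cdot, x')} = \iint k_\lambda(\lambda')\, \beta_x(d\lambda') \beta_{x'}(d\lambda).
\]
This proves the symmetry.

(iii) Take $(U, m) = (\ell, 0)$ or $(U, m) = (-\Theta(\cdot, x), 1)$. In both cases $\bra{U, 1} = 1$, and $U$ extends to $\C$ by
\[
	U(w) = \text{const} + 2 \int \log|w - \lambda|\, U(\lambda) \varrho(d\lambda) - 2m \log|w - x|.
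\]
At infinity, $U(w) = 2(1 - m) \log|w| + O(1)$. On the open set $\{U < 0\}$ the function $U$ is superharmonic. So $\max(-U, 0)$ is a bounded continuous subharmonic function on $\C$, hence a constant. The constant is zero because $\bra{U, 1} = 1$.

Thus $U$ is a positive harmonic function in the upper half-plane. By Harnack's inequality, $\liminf_{y \downarrow 0} U(\lambda + iy)/y > 0$ for real $\lambda$. If $U(\lambda) = 0$, then $\partial_y U(\lambda + iy) \to 2\pi c \rho_c(\lambda) U(\lambda) = 0$ as $y \downarrow 0$, which is a contradiction. Hence $U > 0$ on $\R$. Since $\ell$ is continuous and tends to infinity at infinity, $\ell_0 > 0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:tau}}\label{sect:tau}

Fix $n$ and $g$ as in the theorem. In this section $\|\cdot\|_p$ is the norm of $L^p(\Prob \otimes \varrho)$, with $p < \infty$. The symbol $\|\cdot\|$ still denotes the norm of $L^2(\varrho)$, so it may be random. We write $X \preceq Y$ if $X \le C_\eps n^\eps Y$ for every $\eps > 0$, uniformly in $n$ and $g$. Define
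\[
	\cA = \sum_i P_{ii} \delta_{\lambda_i}, \qquad \cA(f) = \int f d\cA.
\]
This measure has mass $n$. It is the sum of the spectral measures of $J$ at the sites $1, \dots, n$. The first lemma expresses $\phi$ in terms of $\cA$, and the second expresses $\cA$ in terms of $\phi$.

\begin{lemma}\label{lem:Thouless}
For almost every $\lambda$,
\begin{equation}\label{Thouless}
	\phi(\lambda) = \log \frac{\tau_{n-1}}{\tau_n} - g(\lambda) + \cA(k_\lambda) + r_1(\lambda),
\end{equation}
where $\|r_1\|_p \preceq 1$ for every $p$. Moreover, $\|\phi\|_p \preceq n$, and $\log \tau_n$ has finite moments of all orders.
\end{lemma}

\begin{proof}
By \eqref{k-bound} and Minkowski's inequality, the $L^p(\varrho)$ norm of $\lambda \mapsto \cA(|k_\lambda|)$ is at most $C \sum_{k \le n} (1 + J^2(k,k))$. By Proposition~\ref{prop:flow}(ii), its norm $\|\cdot\|_p$ is $\preceq n$. Fix $\lambda$ with $\cA(|k_\lambda|) < \infty$.

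Let $\mathbb Q$ be the law on sets $I$ of size $n - 1$ given by the weights in \eqref{Heine}. Put $X = \sum_{i \in I} k_\lambda(\lambda_i)$, and let $\mathbb Q'$ be the law proportional to $e^X \mathbb Q$. Comparing \eqref{Heine} with \eqref{add-remove}, we find
\[
	\phi(\lambda) + g(\lambda) = \log \frac{\tau_{n-1}}{\tau_n} + \log \Ex_{\mathbb Q} [e^X].
\]
By Jensen's inequality, $\Ex_{\mathbb Q}[X] \le \log \Ex_{\mathbb Q}[e^X] \le \Ex_{\mathbb Q'}[X]$.

The inclusion probabilities under $\mathbb Q$ are the diagonal entries of the projection onto the polynomials of degree less than $n - 1$. Those under $\mathbb Q'$ are the diagonal entries of the projection onto the polynomials of degree less than $n$ which vanish at $\lambda$. Each of these projections is $P$ minus a projection of rank one. Therefore
\[
	- \int k_\lambda d\beta \le r_1(\lambda) \le - \int k_\lambda d\beta',
\]
where $\beta$ is the spectral measure of $J$ at the site $n$, and $\beta'$ is a probability measure with $\beta' \le \cA$. Applying Jensen's inequality again,
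\[
	- \log \big[(J - \lambda)^2(n,n)\big] \le r_1(\lambda) \le 4 \log \int |\lambda - x|^{-1/2} \cA(dx).
\]
The upper bound gives $\int e^{r_1/4} d\varrho \le Cn$. The lower bound is controlled by Proposition~\ref{prop:flow}(ii). Hence $\|r_1\|_p \preceq 1$.

Finally, $\tau_k(0) / \tau_{k-1}(0) = b_0^2 \cdots b_{k-1}^2$, with $\tau_0 = 1$. So \eqref{tau-derivatives} gives
\[
	\log \frac{\tau_{k-1}(g)}{\tau_k(g)} = - \sum_{l=0}^{k-1} \log b_l^2 + \int_0^1 g(\Phi_{tg} H)(k,k)\, dt.
\]
For $k \le n$, the norm $\|\cdot\|_p$ of the right hand side is $\preceq n$. This proves the remaining assertions.
\end{proof}

Let $\bar\alpha(z) = \one_{\{u < \bar\phi(\lambda)\}}$. Functions of $\lambda$ are also regarded as functions of $z = (\lambda, u)$, and $\phi_\pm = \max(\pm\phi, 0)$.

\begin{lemma}\label{lem:Mecke}
For deterministic $f \in L^4(\varrho)$,
\begin{equation}\label{Mecke}
	\cA(f) = \bra{f, \phi_+} + I_1(f \bar\alpha) + r_2(f),
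\end{equation}
where $\Ex[r_2(f)^2] \le C \|f\|_4^2\, (1 + \|\phi - \bar\phi\|_2)$.
\end{lemma}

\begin{proof}
Define
\[
	\alpha(z; \cN) = 1 - \frac{\tau_n(\cN)}{\tau_n(\cN + \delta_z)} = \frac{1}{1 + e^{u - \phi(\lambda)}}.
\]
Elementary integration gives, with an absolute constant $C$,
\begin{equation}\label{logistic}
\begin{gathered}
	\int \alpha (1 - \alpha) du = 1, \qquad \int |\alpha - \bar\alpha| du \le |\phi - \bar\phi| + 2,\\
	\Big| \int \alpha\, e^{-e^{-u}} du - \phi_+ \Big| \le C.
\end{gathered}
\end{equation}
By the second identity in \eqref{add-remove}, for $i \ne j$,
\begin{equation}\label{cavity}
	\alpha(z_i; \cN - \delta_{z_i}) = P_{ii}, \qquad
	\alpha(z_i; \cN - \delta_{z_i} - \delta_{z_j}) = P_{ii} + \frac{P_{ij}^2}{1 - P_{jj}}.
\end{equation}
Put $U = f (\alpha - \bar\alpha)$, which is integrable by \eqref{logistic} and Lemma~\ref{lem:Thouless}. Then
\[
	\cA(f) = \int f \alpha\, d\fm + I_1(f \bar\alpha) + \mathcal I(U).
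\]
The first term differs from $\bra{f, \phi_+}$ by at most $C \|f\|$. It remains to bound $\mathcal I(U)$.

We estimate the two terms in \eqref{isometry}. By \eqref{logistic} and the Cauchy--Schwarz inequality,
\[
	\Ex \int U^2 d\fm \le \Ex \int f^2 (|\phi - \bar\phi| + 2) d\varrho \le C \|f\|_4^2\, (1 + \|\phi - \bar\phi\|_2).
\]
Since $P$ is a projection, $P_{ij}^2 \le (1 - P_{ii})(1 - P_{jj})$ and $\sum_{j \ne i} P_{ij}^2 = P_{ii}(1 - P_{ii})$. By the Mecke formula and \eqref{cavity},
\begin{align*}
	\Ex \iint |D_{z'} U(z) D_z U(z')|\, d\fm^{\otimes 2}
	&= \Ex \sum_{i \ne j} \frac{|f(\lambda_i) f(\lambda_j)|\, P_{ij}^4}{(1 - P_{ii})(1 - P_{jj})} \\
	&\le \Ex \sum_i f(\lambda_i)^2 P_{ii} (1 - P_{ii}) \\
	&= \Ex \int f^2 \alpha (1 - \alpha) d\fm \le \|f\|^2.
\end{align*}
Apply \eqref{isometry} to $U \one_{\{|u| \le M, |f| \le M\}}$ and let $M \to \infty$. The corresponding integrals converge to $\mathcal I(U)$ in $L^1(\Prob)$, so Fatou's lemma completes the proof.
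\end{proof}

We now solve the pair of equations \eqref{Thouless} and \eqref{Mecke}. Define
\[
	\xi(\lambda) = I_1\big(\Theta(\lambda, \cdot) \bar\alpha\big), \qquad \Delta = \phi - \bar\phi - \xi.
\]
By Lemma~\ref{lem:dressing}, $|\bar\phi(\lambda)| \le C n (1 + |\lambda|)^d$. For $j \ge 2$, the $j$th cumulant of the centered variable $\xi(\lambda)$ is $\int \Theta(\lambda, \cdot)^j \bar\alpha\, d\fm = O(n \log^j(2 + |\lambda|))$. Hence, for every $p$,
\begin{equation}\label{a-priori}
	\|\xi\|_p \le C_p \sqrt n, \qquad \|\bar\phi\|_p + \|\Delta\|_p \preceq n.
\end{equation}

\begin{proposition}\label{prop:linear}
We have $\|\Delta\|_2 \preceq n^{1/4}$.
\end{proposition}

\begin{proof}
Insert \eqref{Mecke} with $f = k_\lambda$ into \eqref{Thouless}, and use $\phi = \phi_+ - \phi_-$. Also apply \eqref{Mecke} with $f = 1$. This gives
\begin{align*}
	(1 - \cK) \phi_+(\lambda) &= \phi_-(\lambda) - g(\lambda) + I_1(k_\lambda \bar\alpha) + r_1(\lambda) + r_2(k_\lambda) + \text{const},\\
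	\bra{\phi_+, 1} &= n - I_1(\bar\alpha) - r_2(1).
\end{align*}
By Lemma~\ref{lem:dressing}(i) and the definitions of $\bar\phi$ and $\Theta$,
\begin{equation}\label{closed}
	\phi_+ = \bar\phi + \xi + G \phi_- + r,
\end{equation}
where $r = G(r_1 + r_2(k_\cdot)) - r_2(1) \ell$. The two preceding lemmas, \eqref{k-bound} and \eqref{a-priori} imply
\begin{equation}\label{r-bound}
	\|r\|_2^2 \preceq 1 + \|\phi - \bar\phi\|_2 \preceq \sqrt n + \|\Delta\|_2.
\end{equation}

The term $\phi_-$ comes from the boundary of the half-line, and we show that it is small. Let $y = (|Gg| + |\xi| - \ell_0 n / 2)_+$, so that $\bar\phi + \xi \ge \ell_0 n / 2 - y$. We have $\|Gg\|_p + \|\xi\|_p \le C_p n^{1 - \kappa}$ for every $p$, and therefore $\|y\|_2 \le C$. Take the inner product of \eqref{closed} with $\phi_-$. Since $\phi_+ \phi_- = 0$ and $G \ge C^{-1} \Pi$,
\[
	C^{-1} \|\Pi \phi_-\|^2 + \frac{\ell_0 n}{2} \bra{\phi_-, 1} \le (\|r\| + \|y\|) \|\phi_-\|.
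\]
Now $\|\phi_-\|^2 = \|\Pi \phi_-\|^2 + \bra{\phi_-, 1}^2 / c$ and $0 \le \bra{\phi_-, 1} \le \sqrt c\, \|\phi\|$. It follows that
\[
	\|\phi_-\| \le C (1 + \|\phi\| / n) (\|r\| + \|y\|).
\]
By \eqref{closed}, $\Delta = (G - 1) \phi_- + r$, so $\|\Delta\|$ satisfies the same bound.

By Lemma~\ref{lem:Thouless}, the event $\|\phi\| > n^{1 + \eps}$ has probability $O(n^{-A})$ for every $A$. By \eqref{a-priori}, its contribution to $\Ex \|\Delta\|^2$ is bounded. Together with \eqref{r-bound}, this yields $\|\Delta\|_2^2 \preceq \sqrt n + \|\Delta\|_2$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\rm\ref{thm:tau}]
Let $F = \log \tau_n - I_1(f_1) - \frac12 I_2(f_2)$. By \eqref{add-remove},
\begin{align*}
	D_z F &= \log(1 + e^{\phi - u}) - (\bar\phi - u)_+ - \bar\alpha \xi \\
	&= \big[\log(1 + e^{\phi - u}) - (\phi - u)_+\big] + \big[(\phi - u)_+ - (\bar\phi - u)_+ - \bar\alpha (\phi - \bar\phi)\big] + \bar\alpha \Delta.
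\end{align*}
The integral in $u$ of the square of the first bracket is an absolute constant. The second bracket is bounded by $|\phi - \bar\phi|$, and it vanishes unless $u$ lies between $\phi$ and $\bar\phi$. The Poincar\'e inequality \eqref{Poincare} therefore gives
\[
	\Var(F) \le C\, \Ex \int \Big(1 + |\xi|^3 + \Delta^2 (1 + |\Delta| + |\bar\phi|)\Big) d\varrho.
\]
By \eqref{a-priori}, the factor $1 + |\Delta| + |\bar\phi|$ can be replaced by $n^{1 + \eps}$ at the cost of a bounded error. Proposition~\ref{prop:linear} and \eqref{a-priori} now show that $\Var(F) \preceq n^{3/2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sect:GK}

Let $X$ be a finite linear combination of variables $\int f_0(\Phi_g L) \beta(dg)$, where $f$ is a local polynomial and $\beta$ is a finite measure with compact support. Let $X_n$ be its translates, and put
\[
	[X]^2 = \sum_{n \in \Z} \Cov(X_n, X_0) = \lim_{M \to \infty} \frac1M \Var\Big(\sum_{n=1}^M X_n\Big).
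\]
By Proposition~\ref{prop:flow}, the series converges absolutely, and $[\,\cdot\,]$ is a Hilbertian seminorm invariant under all flows. For polynomials $g$ and $h$, Bochner's theorem gives a finite symmetric measure $\sigma_{g,h}$ with
\[
	\sum_{n \in \Z} \Cov\big(j_n^{g,h}(\Phi_{tg} L), j_0^{g,h}(L)\big) = \int e^{i \omega t} \sigma_{g,h}(d\omega).
\]
Let $\fD(g,h)$ and $\fL(g,h)$ be the expressions in Theorem~\ref{thm:main} with $v_g$ in place of $v$. They are finite by Lemma~\ref{lem:dressing}. The theorem concerns the case $g(\lambda) = \lambda$.

\subsection{Currents averaged over two flows}

To move both derivatives in \eqref{tau-derivatives} onto a test function, we first average over the flow of $h$ as well, on a shorter time scale. Let $\eta, \theta \in C_c^\infty(\R)$ be real, with $\theta$ even and $\int \theta = 1$. For large $T$, put $R = T^{9/10}$ and
\[
	\Psi(t, s) = \eta(t/T)\, \frac{\theta(s/R)}{R}, \qquad X^T = \iint \Psi(t,s)\, j_0^{g,h}(\Phi_{tg + sh} L)\, dt\, ds.
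\]

\begin{proposition}\label{prop:smoothed}
As $T \to \infty$, we have $T^{-2} [X^T]^2 \to \fD(g,h) (\int \eta)^2$. If in addition
\begin{equation}\label{moments}
	\int t^k \eta(t) dt = 0, \qquad k = 0, \dots, 9,
\end{equation}
then $T^{-1} [X^T]^2 \to \fL(g,h) \int \eta^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to two Poisson integrals.}
Let $N = T^{11/10}$. For $\chi \in C_c^\infty((1,2))$, put $F_\chi = \sum_n \chi(n/N) X_n^T$. Choose $\chi_1$ with integral one, and $\chi_2$ equal to one on a neighborhood of the support of $\chi_1$. On the support of $\Psi$ we have $|tg + sh| \le C N^{10/11}$. By Proposition~\ref{prop:flow}(iii),
\begin{equation}\label{two-cutoffs}
	\Cov(F_{\chi_1}, F_{\chi_2}) = (N + O(1)) [X^T]^2 + o(1).
\end{equation}
By the same proposition, replacing $L$ by $H$ changes $F_\chi$ by $o(1)$ in $L^2(\Prob)$. After this replacement, \eqref{tau-derivatives} and integration by parts turn $F_\chi$ into
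\[
	\sum_n \chi(n/N) \iint \partial_t \partial_s \Psi(t,s) \log \tau_n(tg + sh)\, dt\, ds.
\]
Note that $\iint |\partial_t \partial_s \Psi| \le C/R$, and that $N^{7/4} / R = T^{41/40}$, whereas $\sqrt{NT} = T^{42/40}$. Theorem~\ref{thm:tau} with $\kappa = 1/20$ and small $\eps$ thus gives
\begin{equation}\label{F-expansion}
	F_\chi - \Ex[F_\chi] = I_1(K_1^\chi) + \tfrac12 I_2(K_2^\chi) + o(\sqrt{NT}) \quad \text{in } L^2(\Prob).
\end{equation}
To write the kernels, assign to $z = (\lambda, u)$ the position
\[
	x = x_0 + t v_g(\lambda) + s v_h(\lambda), \qquad x_0 = u / \ell(\lambda),
\]
so that $\bar\phi(\lambda) - u = \ell(\lambda) (n - x)$. Below, $x', x_0', v_g', v_h', \ell'$ denote the same quantities for $z'$. Then
\begin{align*}
	K_1^\chi(z) &= \ell \iint \partial_t \partial_s \Psi \sum_n \chi(n/N) (n - x)_+\, dt\, ds,\\
	K_2^\chi(z, z') &= \Theta(\lambda, \lambda') \iint \partial_t \partial_s \Psi \sum_n \chi(n/N) \one_{\{n > x \vee x'\}}\, dt\, ds.
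\end{align*}

Let $w$ stand for a bound of the form $C(1 + |\lambda|)^C$, or $C(1 + |\lambda| + |\lambda'|)^C$ for functions of two points. It may change from line to line. On the support of $\Psi$ we have $|x - x_0| \le wT$. All kernels below therefore vanish unless their arguments lie in a set $\cS = \{u \le CN (1 + |\lambda|)^C\}$. By the decay of $\varrho$ and of $e^{-e^{-u}}$,
\begin{equation}\label{volume}
	\int_\cS w\, (1 + |u|/N)^2 d\fm \le CN, \qquad \int_{\cS^2} w\, \Theta^2 d\fm^{\otimes 2} \le C N^2.
\end{equation}
We call a kernel \emph{negligible} if its squared $L^2$ norm is $o(NT)$.

\emph{Step 2: the first chaos.}
Let $Y(x) = \int \chi(y/N) (y - x)_+ dy$, so that $Y''(x) = \chi(x/N)$. Replacing the sum in $K_1^\chi$ by $Y(x)$ changes it by $O(N + |x|)$. By \eqref{volume}, the resulting error in $K_1^\chi$ has squared norm $O(N^3 / R^2)$, so it is negligible. After integration by parts, what remains is
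\begin{equation}\label{K1}
	\ell\, v_g v_h \iint \Psi(t,s) \chi(x/N)\, dt\, ds.
\end{equation}
Substitute $u = N \ell y$. Then \eqref{K1}, divided by $T$, tends to $\ell v_g v_h \chi(y) \int \eta$. Since $\int \chi_1 \chi_2 = 1$, dominated convergence gives
\begin{equation}\label{K1-limit}
	\frac{1}{N T^2} \int K_1^{\chi_1} K_1^{\chi_2} d\fm \to \fD(g,h) \Big(\int \eta\Big)^2.
\end{equation}
Under \eqref{moments}, Taylor expansion in $t$ bounds \eqref{K1} by $w T (T/N)^{10} = w$. In that case $K_1^\chi$ is negligible.

\emph{Step 3: the second chaos.}
The sum in $K_2^\chi$ equals $-Y'(x \vee x') + O(1)$. The error has squared norm $O(N^2 / R^2)$ and is negligible. Integrating the main term by parts in $s$, we obtain, for almost every $(z, z')$,
\[
	\Theta \iint \partial_t \Psi\ \chi\Big(\frac{x \vee x'}{N}\Big) \Big( v_h' + (v_h - v_h') \one_{\{x > x'\}} \Big) dt\, ds.
\]
Here $\iint |\partial_t \Psi| \le C$. Replace $x \vee x'$ by $x_0 \vee x_0'$ in the argument of $\chi$. The error is at most $|\Theta| w T / N$, with squared norm $O(T^2)$, so it is negligible too. The term $v_h'$ then integrates to zero, and we are left with
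\begin{equation}\label{K2}
	\Theta\, (v_h - v_h')\, \chi\Big(\frac{x_0 \vee x_0'}{N}\Big) \iint \partial_t \Psi\, \one_{\{x > x'\}}\, dt\, ds.
\end{equation}
Only pairs whose trajectories cross contribute to this kernel.

Substitute $x_0 = Ny$ and $x_0' = x_0 + T \zeta$, so that $du\, du' = NT \ell \ell'\, dy\, d\zeta$. Put $V = v_g - v_g'$. The double integral in \eqref{K2} becomes
\[
	\iint \frac{d\eta}{dt}(t)\, \theta(s)\, \one_{\{t V + (R/T) s (v_h - v_h') > \zeta\}}\, dt\, ds.
\]
It is bounded, and it vanishes for $|\zeta| > w$. For $V \ne 0$ it converges to $-\sgn(V)\, \eta(\zeta / V)$. For $V = 0$ and $\zeta \ne 0$ it converges to zero. The factor involving $\chi$ converges to $\chi(y)$ and restricts $y$ to $|y| \le w$. For $y > 0$, the factors $e^{-e^{-u}}$ and $e^{-e^{-u'}}$ tend to one. By dominated convergence, $K_2^\chi$ has squared norm $O(NT)$, and
\begin{equation}\label{K2-limit}
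	\frac{1}{2NT} \int K_2^{\chi_1} K_2^{\chi_2} d\fm^{\otimes 2} \to \fL(g,h) \int \eta^2.
\end{equation}
Both assertions now follow from \eqref{two-cutoffs}, \eqref{F-expansion}, Step~2 and \eqref{K2-limit}.
\end{proof}

\subsection{Removing the auxiliary flow}

Fix a nonzero, nonnegative, even function in $C_c^\infty((-1/2, 1/2))$, and let $\eta_0$ be its tenth derivative. Then $\eta_0$ satisfies \eqref{moments}, and its Fourier transform $\hat\eta_0(\omega) = \int e^{i \omega t} \eta_0(t) dt$ has no zero in $(0, 3]$.

\begin{lemma}\label{lem:remove}
Let $\tilde X^T = \int \eta(t/T)\, j_0^{g,h}(\Phi_{tg} L)\, dt$. Then $[X^T - \tilde X^T]^2 = O(R)$.
\end{lemma}

\begin{proof}
First apply Proposition~\ref{prop:smoothed} to the pair $(h, h)$ and the function $\eta_0$. It gives
\[
	T \int |\hat\eta_0(T\omega)|^2 |\hat\theta(R\omega)|^2 \sigma_{h,h}(d\omega) = O(1).
\]
Since $R/T \to 0$ and $\hat\theta(0) = 1$, we get $\sigma_{h,h}((1/T, 2/T]) = O(1/T)$. The measure $\sigma_{h,h}$ is finite and symmetric, so summing over dyadic intervals yields
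\begin{equation}\label{linear-bound}
	\sigma_{h,h}(\{0 < |\omega| \le \eps\}) \le C \eps \quad \text{for all } \eps > 0.
\end{equation}

Let $W$ be the odd function with $W(s) = \int_s^\infty \theta$ for $s > 0$. By the fundamental theorem of calculus, the identity \eqref{third}, and integration by parts in $t$,
\begin{align*}
	X^T - \tilde X^T &= \iint \eta(t/T) W(s/R)\, \partial_s j_0^{g,h}(\Phi_{tg + sh} L)\, dt\, ds\\
	&= - \iint \partial_t \big(\eta(t/T)\big) W(s/R)\, j_0^{h,h}(\Phi_{tg + sh} L)\, dt\, ds.
\end{align*}
Use the triangle inequality in $t$ and the invariance of the seminorm under $\Phi_{tg}$. Since $\hat W(0) = 0$ and $|\hat W(\omega)| \le C \min(1, 1/|\omega|)$, we obtain
\[
	[X^T - \tilde X^T]^2 \le C R^2 \int |\hat W(R\omega)|^2 \sigma_{h,h}(d\omega) \le C \int_{\omega \ne 0} \min(R^2, \omega^{-2})\, \sigma_{h,h}(d\omega).
\]
The last integral is $O(R)$ by \eqref{linear-bound}.
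\end{proof}

\begin{proof}[Proof of Theorem~\rm\ref{thm:main}]
Take $g(\lambda) = \lambda$. Since $R = o(T)$, Lemma~\ref{lem:remove} shows that Proposition~\ref{prop:smoothed} also holds for
\[
	[\tilde X^T]^2 = T^2 \int |\hat\eta(T\omega)|^2 \sigma_h(d\omega).
\]
Choosing $\eta$ with integral one, we get $\sigma_h(\{0\}) = \fD(h)$.

Define $\sigma^T(B) = T \sigma_h(T^{-1} B \setminus \{0\})$. For every $\eta$ satisfying \eqref{moments},
\[
	\int |\hat\eta|^2 d\sigma^T \to \frac{\fL(h)}{2\pi} \int |\hat\eta(\omega)|^2 d\omega.
\]
Apply this to $\eta_0$ and to $\eta_0 + \eta_0(\cdot - y)$, $y \in \R$. We find that the Fourier transforms of the symmetric measures $|\hat\eta_0|^2 \sigma^T$ converge pointwise to that of $\frac{\fL(h)}{2\pi} |\hat\eta_0|^2 d\omega$. By L\'evy's continuity theorem, the measures converge weakly. In particular,
\[
	T \sigma_h((1/T, 2/T]) = \sigma^T((1, 2]) \to \frac{\fL(h)}{2\pi}.
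\]
Summing over dyadic intervals proves \eqref{low-frequency}.

By \eqref{low-frequency}, $\sigma^T$ converges vaguely to $\frac{\fL(h)}{2\pi} d\omega$, and $\sigma^T([-y, y]) \le Cy$ for all $y$ and $T$. Therefore
\[
	\frac1T \int_0^T \!\! \int_0^T \big(C_h(t - t') - \fD(h)\big) dt\, dt' = \int \frac{4 \sin^2(\omega/2)}{\omega^2} \sigma^T(d\omega) \to \fL(h).
\]
This is \eqref{GK}.

Next, let $S(n, t) = \Cov(Q_n^h(t), Q_0^h(0))$, and let $c_n$ be the covariance of $\int_0^t j_n^h$ and $\int_0^t j_0^h$. The conservation law and stationarity give
\[
	S(n, t) + S(-n, t) - 2 S(n, 0) = c_{n-1} + c_{n+1} - 2 c_n.
\]
All terms decay faster than any power of $n$. Multiplying by $n^2$ and summing, we get
\[
	\sum_n n^2 \big(S(n,t) - S(n,0)\big) = \sum_n c_n = \int_0^t \!\! \int_0^t C_h(s - s')\, ds\, ds',
\]
and \eqref{spreading} follows.

It remains to prove positivity. If $v_h$ is constant, then it is zero, because $\bra{Gh, 1} = 0$ and $\bra{\ell, 1} = 1$. By \eqref{dressing}, $h$ is then constant. In particular, there are points $\lambda_*$ and $\lambda^*$ with $v(\lambda_*) \ne v(\lambda^*)$. Suppose that $\fL(h) = 0$. By Lemma~\ref{lem:dressing}(iii) and continuity, $v_h(\lambda) = v_h(\lambda')$ whenever $v(\lambda) \ne v(\lambda')$. Every value of $v$ differs from $v(\lambda_*)$ or from $v(\lambda^*)$. Hence $v_h$ is constant, and so is $h$.
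\end{proof}

\section{Concluding remarks}

\begin{remark}[Comparison with the usual dressing]\label{rem:DBD}
Suppose that $1 - \cK$ is invertible. Put $f^{\rm dr} = (1 - \cK)^{-1} f$ and $K^{\rm dr}(\lambda, \lambda') = (k_{\lambda'})^{\rm dr}(\lambda)$. Then \eqref{dressing} gives
\[
	\ell = \frac{1^{\rm dr}}{\bra{1^{\rm dr}, 1}}, \qquad v_h = \frac{h^{\rm dr}}{\ell} - \bra{h^{\rm dr}, 1}, \qquad
	\Theta(\lambda, \lambda') = K^{\rm dr}(\lambda, \lambda') - \frac{1^{\rm dr}(\lambda) 1^{\rm dr}(\lambda')}{\bra{1^{\rm dr}, 1}}.
\]
The formula of \cite{DBD} refers to currents through a fixed point in physical space, and contains $K^{\rm dr}$. The rank one correction appears because our currents pass through a fixed bond of the lattice. Our proof does not use the invertibility of $1 - \cK$. It therefore includes the pressure at which the mean distance between neighboring particles is zero, where the usual dressing is undefined \cite{A2}.
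\end{remark}

\begin{remark}[Low pressure]
As $c \to 0$, the operator $\cK$ has norm $O(c)$. Hence $c\ell \to 1$, $c\Theta \to -1$, and
\[
	\frac{\fL(h)}{c} \to \frac12 \Ex\big[|Z - Z'|\, (h(Z) - h(Z'))^2\big],
\]
where $Z$ and $Z'$ are independent standard normal variables. This is the value for a gas of hard points, in which each collision transfers the amount $h(Z) - h(Z')$ across one bond.
\end{remark}

The proof of \eqref{low-frequency}, \eqref{GK} and \eqref{spreading} applies without change to every flow $\Phi_{tg}$ of the hierarchy, with $v_g$ in place of $v$. We have not shown that \eqref{GK} holds without the Ces\`aro factor, which would require information on $\sigma_h$ away from the origin. Diffusive corrections out of equilibrium are not treated here either.

\appendix
\section{Toda flows in infinite volume}\label{sect:flow}

We prove Proposition~\ref{prop:flow}. The iteration argument goes back to Lanford, Lebowitz and Lieb \cite{LLL}. Similar comparisons for the flow \eqref{Toda} appear in \cite{A1}.

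\begin{lemma}\label{lem:comparison}
There is a constant $C$, depending only on $d$, with the following property. Consider two solutions of \eqref{hierarchy} for $0 \le t \le 1$. Suppose that at the sites within distance $M$ of $n$, their entries agree initially and stay bounded by $B \ge 1$. If $M \ge C (1 + |g|) B^d$, then their entries at the site $n$ differ by at most $2B e^{-M/C}$.
\end{lemma}

\begin{proof}
The right hand side of \eqref{hierarchy} at a site depends only on entries within distance $d + 1$, with Lipschitz constant at most $\Lambda = C_1 |g| B^d$. Let $\delta_j(t)$ be the largest difference of entries within distance $j(d+1)$ of $n$. Then $\delta_j(t) \le \Lambda \int_0^t \delta_{j+1}$ for $j < m := \lfloor M / (d+1) \rfloor$. Hence $\delta_0 \le 2B \Lambda^m / m!$, which gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\rm\ref{prop:flow}]
For a finite Jacobi matrix, the flow \eqref{hierarchy} preserves the eigenvalues and multiplies the spectral measure by $e^{-tg}$, up to normalization \cite{Moser, DNT}. In particular, the flows commute and preserve the operator norm.

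Allow $b_n = 0$, and consider initial data $L'$ with
\[
	1 + |a_n| + b_n \le Z \log(2 + |n|), \qquad n \in \Z.
\]
For $L$, and for any matrix obtained from it by setting entries to zero, this holds with one random $Z$ having finite moments of all orders. Let $L'_M$ be the truncation of $L'$ to $[-M, M]$, extended by zero. All entries of $\Phi_g L'_M$ are bounded by $C Z \log M$.

Let $N \ge 2$ and $|g|, |n| \le N$. Apply Lemma~\ref{lem:comparison} to $L'_M$ and $L'_{M'}$, where $M \le M' \le 2M$ and $M \ge M_0 = C (N Z^d)^2$. The differences are summable along dyadic values of $M$. So the truncated solutions converge to a solution $\Phi_{tg} L'$, and
\begin{equation}\label{entry-bound}
	\text{the entries of $\Phi_g L'$ at sites $|n| \le N$ are bounded by } C Z \log(NZ).
\end{equation}
This proves existence and (ii). Uniqueness follows from Lemma~\ref{lem:comparison} with $M \to \infty$. Uniqueness implies that the flows commute with translations. It also gives the group law, since $t \mapsto \Phi_{tg + g'} L'$ is a limit of solutions of \eqref{hierarchy}.

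For the invariance in (i), use periodic approximations instead of truncations. The periodic flows preserve the operator norm, so they converge to the same limit. For large periods they are Hamiltonian in the variables $(a_n, \log b_n^2)$, with a constant Poisson structure, and thus preserve Lebesgue measure in these variables. They also conserve the sums of $a_n^2/2 + b_n^2$ and of $\log b_n^2$ over a period. Hence they preserve the product law of the entries, and so does their limit.

For (iii), let $L'$ be obtained from $L$ by setting to zero a given set of entries outside $[-M, M]$, and let $|g| \le C M^{1 - \kappa}$. For large $M$, on the event $Z \le M^{\kappa / (2d)}$, the bound \eqref{entry-bound} allows us to apply Lemma~\ref{lem:comparison} at all sites on which $f_0$ depends. The complementary event has probability $O(M^{-A})$ for every $A$. Using \eqref{entry-bound} on that event too, we obtain
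\[
	\Ex\big[(f_0(\Phi_g L) - f_0(\Phi_g L'))^2\big] = O(M^{-A}).
\]
By translation invariance the same holds around any site. Taking $M = \lfloor n/3 \rfloor$ gives the comparison with $H$. It also gives the covariance bound, because the truncations around $0$ and around $n$ are independent.

For (iv), let $\nu^M$ be the spectral measure of the truncation $H_M$. The spectral measure of $\Phi_g H_M$ is $e^{-g} \nu^M / Z_M$, where $Z_M$ is the normalizing constant. The entries of $H$ and $\Phi_g H$ grow at most logarithmically, so their spectral measures are determined by moments, by Carleman's criterion. Convergence of entries therefore implies that $\nu^M$ converges weakly to $\nu_c$, and that $e^{-g} \nu^M / Z_M$ converges weakly to the spectral measure of $\Phi_g H$. Testing both limits on continuous functions of compact support, we see that $Z_M$ has a finite positive limit and that the second limit is proportional to $e^{-g} \nu_c$.
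\end{proof}

\end{document}
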